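\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cc}{\mathfrak{c}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\crit}{\mathrm{crit}}
\newcommand{\ran}{\mathrm{ran}}
\newcommand{\Git}{\Gamma_{\rm it}}
\newcommand{\pf}{\noindent{\sc Proof.} }
\newcommand{\done}[1]{\hfill$\square$ (#1)\bigskip}

\begin{document}
\setcounter{section}{-1}

\begin{center}
{\Large \bf Projective determinacy from the failure}\\[2mm]
{\Large \bf of the transversal hypothesis}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction.}

The {\em transversal hypothesis} $TH(\kappa^+)$ says that there are $\kappa^{++}$ functions from $\kappa^+$ to $\kappa$, any two of which agree only on a bounded set. It is true in $L$. In \cite{BK}, Benda and Ketonen show that it makes every uniform ultrafilter on $\kappa^+$ $(\kappa,\kappa^+)$-regular: the ultrafilter contains $\kappa^+$ sets, any $\kappa$ of which have empty intersection. It also refutes the Chang conjecture $(\kappa^{++},\kappa^+)\twoheadrightarrow(\kappa^+,\kappa)$. For $\kappa=\aleph_m$, both a nonregular ultrafilter and the Chang conjecture can be obtained from a huge cardinal, the latter together with $GCH$ (cf.\ \cite{FMS}, \cite{For}).

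The published lower bounds are far smaller. Ketonen \cite{Ket} gets $0^\#$ from such an ultrafilter. Deiser and Donder \cite{DD} and Cox \cite{Cox} get many measurable cardinals from such ultrafilters on $\omega_1$ and on $\omega_2$. Donder and Koepke \cite{DK} get $0^\#$ from the weak Chang conjecture at $\kappa^+\geq\omega_2$. Schindler \cite{Chang} gets a strong cardinal from the full Chang conjecture at $\kappa=\aleph_m$, where $m\geq 2$ and $2^{\aleph_{m-1}}=\aleph_m$.

One would like to know whether principles of this kind reach Woodin cardinals, and beyond them projective determinacy. The first step requires dealing with overlapping extenders. The second requires moreover that mice can be transferred from smaller sets to larger ones, an obstacle discussed by Adolf in \cite{AdRefl}. In \cite{AdLong} he obtains $PD$ from $GCH$ and a Chang conjecture which involves infinitely many cardinals at once.

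We show that $PD$ follows already from the failure of $TH$ at a single cardinal, for instance at $\aleph_3$ under $GCH$. Write $\cc$ for $2^{\aleph_0}$.

\begin{thm}\label{main}
Let $\kappa$ be an infinite cardinal with $\kappa^{\cc}=\kappa$ and $2^\kappa=\kappa^+$. If $TH(\kappa^+)$ fails, then $M_n^\#(A)$ exists for all $n<\omega$ and all $A\subset\kappa^+$. In particular, $PD$ holds.
\end{thm}

\begin{cor}\label{maincor}
Assume $GCH$, and let $\kappa\geq\aleph_2$ be regular. Each of the following implies $PD$.

(a) Some uniform ultrafilter on $\kappa^+$ is not $(\kappa,\kappa^+)$-regular.

(b) $(\kappa^{++},\kappa^+)\twoheadrightarrow(\kappa^+,\kappa)$.

(c) Every $f\colon\kappa^+\to\kappa^+$ lies below some canonical function on a stationary set of points of cofinality $\kappa$.
\end{cor}

One ingredient of our proof appears in Schindler's note \cite{UW}, where background extenders are replaced by much weaker certificates. That works because a countable structure belongs to both of the models concerned, and because its embeddability is a simple enough statement to pass from one model to the other. We use this observation to certify a mouse $P$ which does {\em not} belong to a given model $H$. We list all the bad countable structures, and for each of them we rank the finite attempts to embed it into $P$. If $H$ is tall enough and closed under $\cc$-sequences, it contains every piece of size $\cc$ of this certificate. It cannot tell the true pieces from false ones. But the union of any $\omega$-chain of pieces, true or false, again certifies a mouse. This lets $H$ bound the iterates of $P$, and it puts $P$ into $H$ when $P$ is canonical. The two obstacles above are removed by these two facts.

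The bounding is a Kunen--Martin argument; I recall such arguments being applied to iterations by Hjorth (cf.\ \cite[\S7]{CMIP}). The second fact is modelled on Gitik's game, as used in \cite{GM} and \cite{Chang}. Mitchell \cite[\S5]{Mit} reports Gitik's expectation that this game has no natural limit once uncountable sequences are available. The induction on $n$ follows the pattern of Woodin's core model induction (cf.\ \cite{FMSch}, \cite{GSS}).

Our method does not reach $\kappa=\aleph_1$. So it leaves open Problem 2 of \cite{AIM}, on $(\aleph_3,\aleph_2)\twoheadrightarrow(\aleph_2,\aleph_1)$, and Problem 2 of \cite{Irv}, on bounding at $\omega_2$.

\section{Tests and certificates.}

Premice are those of \cite{OIMT}, built over a set of ordinals. We write $o(P)$ for $P\cap OR$, and $P||\gamma$ for the initial segment of $P$ of height $\gamma$ with its top extender removed.

\begin{defn}\label{test}
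A {\em test} is a set $\Gamma\subset HC$ of structures with universe $\omega$, for a fixed countable language. A structure $P$ {\em passes} $\Gamma$ iff no member of $\Gamma$ embeds elementarily into $P$.

An {\em attempt} is a pair $(\mathfrak m,s)$, where $\mathfrak m\in\Gamma$ and $s\in P^k$ for some $k<\omega$, such that $s$ has the same type in $P$ as $(0,\dots,k-1)$ has in $\mathfrak m$. A {\em $\Gamma$-certificate} for $P$ is an ordinal valued function $r$ on the attempts such that $r(\mathfrak m,s')<r(\mathfrak m,s)$ whenever $s'$ properly extends $s$. Its {\em height} is the supremum of its values.
\end{defn}

Clearly, $P$ passes $\Gamma$ iff it has a $\Gamma$-certificate. If $|P|+\cc\leq\kappa$, the certificate may be taken to have height less than $\kappa^+$. A transitive model of $ZFC^-$ which contains $P$ and $\Gamma$ contains either an embedding or a certificate. Hence it is correct about whether $P$ passes $\Gamma$.

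Let $\Git$ consist of the isomorphic copies on $\omega$ of the countable premice which are not $(\omega,\omega_1+1)$-iterable. A premouse is {\em countably iterable} iff it passes $\Git$. By $M_n^\#(y)$ we mean the countably iterable $y$-premouse which is sound over $y$, is not $n$-small, and has only $n$-small proper initial segments. We use the following standard facts.

\begin{itemize}
\item $M_n^\#(y)$ is unique, and it is coded by its $\Sigma_1$ theory in parameters from $\sup(y)$.
\item Elementary substructures of $M_n^\#(y)$ collapse to mice of the form $M_n^\#(\bar y)$.
\item If $M_n^\#(y)$ exists for all $y\subset\nu$, where $\nu$ is an infinite cardinal, then it exists for all bounded $y\subset\nu^+$.
\end{itemize}

By the preceding paragraph, a transitive model of $ZFC^-$ which contains $\Git$ identifies $M_n^\#(y)$ correctly whenever it finds a candidate.

For the rest of this section fix the following.

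\bigskip
$(1)$ $H$ is a transitive model of $ZFC^-$ with ${}^\cc H\subset H$. In $H$, $\mu$ is an infinite cardinal, $\mu^\cc=\mu$, and $\mu^+$ exists.

$(2)$ $N\in H$ is a transitive model of $ZFC^-$ which has size $\mu$ in $H$, and $HC\in N$.

$(3)$ $\A=(R;\in,N,\vec p,\vec a)$, where $R$ is a transitive model of $ZFC^-$ with $N\in R$ and $|R|=|N|$, and $\vec p\in N^{<\omega}$, $\vec a\in R^{<\omega}$.

\bigskip
It is not assumed that $R$ or $\vec a$ belongs to $H$.

\begin{defn}\label{copy}
For $\B\equiv\A$ put $Y^\B=\{y : \B\models y\in\dot N\}$. We call $\B$ a {\em copy} of $\A$ iff $HC\subset Y^\B\subset N$, the membership relation of $\B$ on $Y^\B$ is the true one, $Y^\B\prec N$, and $\B$ interprets $\vec p$ by $\vec p$.
\end{defn}

A copy may be ill-founded. However, it is an $\omega$-model, and every set which it believes to have rank in $\dot N$ lies in its well-founded part. If $b\in\{N,\vec p,\vec a\}$ is interpreted in the well-founded part of $\B$, we write $\bar b$ for the transitive collapse of $b^\B$. Thus $\bar N\cong Y^\B$. As $HC\subset Y^\B$, we have $\bar\Gamma=\Gamma$ for every test $\Gamma$ among $\vec p$.

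\begin{lemma}\label{passes}
Let $\Gamma$ be among $\vec p$, and let $P$ and $r$ be among $\vec a$. Suppose that $r$ is a $\Gamma$-certificate for $P$, and that the rank of $P$ and the height of $r$ belong to $N$. Then, in every copy, $\bar P$ is defined and passes $\Gamma$.
\end{lemma}

\pf Both $P^\B$ and the values of $r^\B$ lie in the well-founded part of $\B$. Since $\B$ is an $\omega$-model which contains every member of $\Gamma$, it computes the set of attempts for $\bar P$ correctly. So $r^\B$ yields a true $\Gamma$-certificate for $\bar P$.
\done{\ref{passes}}

Put $D=N\cup(N\times\{N\})$. A {\em piece} is a copy of size $\cc$ whose universe is contained in $D$. The theory of $\A$ is a real, so by $(1)$ the set $\mathbb P$ of all pieces belongs to $H$ and has size at most $\mu$ there. The union of an elementary $\omega$-chain of pieces is a piece.

Let $\A^*$ be isomorphic to $\A$, by a map which is the identity on $N$, and have its universe contained in $D$. A {\em true piece} is an elementary substructure of $\A^*$ of size $\cc$ which includes $HC$. True pieces are pieces. Any true piece, together with any $\cc$ many points of $\A^*$, is contained in a true piece.

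\begin{lemma}\label{bound}
Let $a$ be an ordinal among $\vec a$. Suppose that in every copy the predecessors of $a^\B$ are well-ordered. Then $a<\mu^{+H}$.
\end{lemma}

\pf Consider the pairs $(\B,g)$, where $\B\in\mathbb P$ and $\B\models g\in\dot a$. Put $(\B',g')\lhd(\B,g)$ iff $\B\prec\B'$ and $\B'\models g'\in g$. An infinite $\lhd$-descending sequence would give an elementary chain whose union is a copy with an infinite descending sequence below $\dot a$. So $\lhd$ is well-founded. It belongs to $H$ and has size at most $\mu$ there, so its rank is less than $\mu^{+H}$.

Let $\gamma<a$, let $\gamma^*$ be its image in $\A^*$, and let $\B$ be a true piece containing $\gamma^*$. By induction on $\gamma$, the pair $(\B,\gamma^*)$ has $\lhd$-rank at least $\gamma$, because for each $\beta<\gamma$ we can extend $\B$ to a true piece containing $\beta^*$. Hence $a$ is at most the rank of $\lhd$.
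\done{\ref{bound}}

\begin{lemma}\label{absorb}
Let $a\subset N$ be among $\vec a$. Suppose that any two copies $\B$, $\B'$ with $Y^\B=Y^{\B'}$ agree on the statement $y\in\dot a$ for every $y\in Y^\B$. Then $a\in H$.
\end{lemma}

\pf Work in $H$. Let $\mathbb P_0=\mathbb P$, and take intersections at limits. Let $\mathbb P_{\nu+1}$ consist of those $\B\in\mathbb P_\nu$ such that for every $Y\in[N]^{\cc}$ there is $\B'\in\mathbb P_\nu$ with $\B\prec\B'$ and $Y\subset Y^{\B'}$. The sequence stabilizes at some $\mathbb Q\in H$. An induction on $\nu$, carried out in $V$, shows that every true piece belongs to $\mathbb Q$.

Let $\B,\B'\in\mathbb Q$ and $y\in Y^\B\cap Y^{\B'}$. Extending alternately inside $\mathbb Q$, we get elementary chains starting with $\B$ and with $\B'$ whose unions have the same set $Y$. So $\B$ and $\B'$ agree on $y\in\dot a$. As every $y\in N$ lies in some true piece, it follows that
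$$a=\{y\in N : \exists\,\B\in\mathbb Q\ (y\in Y^\B\wedge\B\models y\in\dot a)\}\in H.$$
\done{\ref{absorb}}

\section{Closed hulls are short.}

From now on, $\kappa$ is an infinite cardinal with $\kappa^\cc=\kappa$. Put $\lambda=\kappa^+$ and $S=\{\alpha<\lambda : {\rm cf}(\alpha)>\cc\}$. For $\xi\in[\lambda,\lambda^+)$ fix a bijection $b_\xi\colon\lambda\to\xi$. The $\xi^{\rm th}$ canonical function is given by $h_\xi(\alpha)={\rm otp}(b_\xi{}''\alpha)$.

A {\em closed hull at $\alpha$} is an elementary map $\pi\colon H\to H_\theta$ such that $H$ is transitive, $|H|=\kappa$, ${}^\cc H\subset H$, $\crit(\pi)=\alpha$, and $\pi(\alpha)=\lambda$. Here $\theta$ is always a sufficiently large regular cardinal.

\begin{lemma}\label{hulls}
Let $p\in H_\theta$ and $\xi\in[\lambda,\lambda^+)$. For all but nonstationarily many $\alpha\in S$ there is a closed hull $\pi$ at $\alpha$ with $p,\xi\in\ran(\pi)$ and $\pi^{-1}(\xi)=h_\xi(\alpha)$.
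\end{lemma}

\pf Take a continuous increasing chain $(X_\alpha:\alpha<\lambda)$ of elementary substructures of $H_\theta$ of size $\kappa$, with $(\kappa+1)\cup\{p,b_\xi\}\subset X_0$ and ${}^\cc X_\alpha\subset X_{\alpha+1}$. On a club we have $X_\alpha\cap\lambda=\alpha$, and then $X_\alpha\cap\xi=b_\xi{}''\alpha$. If also $\alpha\in S$, then ${}^\cc X_\alpha\subset X_\alpha$.
\done{\ref{hulls}}

Fix $n<\omega$ and $x\subset\kappa$. For the rest of this section we assume:

\bigskip
$(*)_{n,x}$ \quad $M_n^\#(y)$ exists for every set of ordinals $y$, but $M_{n+1}^\#(x)$ does not exist.

\bigskip
Let $\T$ be a normal tree of limit length. By $Q(\T)$ we mean the shortest initial segment of $M_n^\#(\M(\T))$, if there is one, which projects strictly below $\delta(\T)$ or defines a counterexample to the Woodinness of $\delta(\T)$. A putative normal tree $\T$ is {\em guided} iff for every limit $\beta<lh(\T)$, $Q(\T\upharpoonright\beta)$ exists and is an initial segment of the well-founded part of $\M^\T_\beta$. Let $\Gamma_n$ be the test given by those countable premice which carry a countable guided putative tree with an ill-founded last model.

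If a premouse passes $\Gamma_n$, then {\em every} guided putative tree on it has only well-founded models. For a counterexample would collapse to a countable one, and the collapse would still be guided.

Under $(*)_{n,x}$ the core model $K=K(x)$ exists. We quote four facts about it.

\bigskip
{\bf (K1)} $K$ has no Woodin cardinals and no superstrong extenders. It is iterable, by a strategy which produces guided trees. If $K||\gamma$ satisfies $ZFC^-$ + ``there is a largest cardinal'' + ``there is no Woodin cardinal,'' then $K||\gamma$ passes $\Gamma_n$.

\medskip
{\bf (K2)} $\nu^{+K}=\nu^+$ for every singular strong limit cardinal $\nu>\kappa$.

\medskip
{\bf (K3)} Two transitive models of $ZFC+(*)_{n,x}$ with the same $H_\lambda$ compute the same $K||\lambda$.

\medskip
{\bf (K4)} Let $\Omega_0>\lambda$ be regular. For all large $\theta$ there is $p\in H_\theta$ such that the following hold whenever $\pi\colon H\to H_\theta$ is a closed hull at $\alpha$ with $p\in\ran(\pi)$. Put $\bar K=\pi^{-1}(K||\Omega_0)$.

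(a) $\alpha^{+\bar K}<\alpha^{+K}$.

(b) $\bar K$ does not move in its comparison with $K$. That is, there is a guided normal tree $\U$ on $K$, which always uses the least disagreement with $\bar K$, whose last model agrees with $\bar K$ below $o(\bar K)$.

(c) Let $\tau>\alpha$ be a cardinal of $\bar K$, and let $\beta$ be least such that $\M^\U_\beta$ agrees with $\bar K$ below $\tau$. If $[0,\beta]_U$ does not drop and $\tau$ is a cardinal of $\M^\U_\beta$, then $i^\U_{0\beta}$ has a critical point $\eta<\alpha$, and $i^\U_{0\beta}(\eta)\geq\tau$.

\bigskip
(K1) is the iterability of $K$ (\cite{CMIP}, \cite{JS}) together with the uniqueness of branches with iterable $Q$-structures (\cite[\S6]{OIMT}). (K2) is weak covering (\cite{MSS}). (K3) comes from the inductive definition of $K$ (\cite[\S6]{CMIP}).

(K4) is the part of the covering argument of \cite{MSS} and \cite{MS} which applies to every countably closed hull. A convenient reference is \cite{SZ}. Clauses (a) and (b) are Requirement 1 there, which holds by \cite[Theorem 2.1]{SZ}. Clause (c) is \cite[Lemma 2.5]{SZ}, which says that $i^\U_{0\beta}$ followed by the lift-up along $\pi\upharpoonright\tau$ has a critical point $\eta<\alpha$ and sends it above $\sup\pi''\tau$. Those papers iterate a soundness witness which agrees with $K$ below $\Omega_0$; this makes no difference here. They also fix a cardinal at which covering is to be proved, which plays no role in these clauses.

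The covering papers are written for the unrelativized $K$ and below a measurable cardinal. We use their results in the form customary in the core model induction: without the measurable, by \cite{JS}, and relativized to $x$ and $M_n^\#$, as in \cite{FMSch} and \cite[\S3]{GSS}.

\bigskip
We now define a function $f_K\colon\lambda\to\lambda$. If $\lambda$ is a limit cardinal of $K$, let $P_\alpha=K||\alpha^{+K}$. Otherwise let $P_\alpha=K||\gamma$, where $\gamma>\alpha$ is least with $K||\gamma\prec K||\lambda$. In both cases, for $\kappa\leq\alpha<\lambda$, $P_\alpha$ has size $\kappa$, and it passes $\Gamma_n$ by (K1). Let $f_K(\alpha)$ be the least ordinal which exceeds the rank of $P_\alpha$ and the height of some $\Gamma_n$-certificate for $P_\alpha$. Put $f_K(\alpha)=0$ for $\alpha<\kappa$.

\begin{thm}\label{short}
Assume $(*)_{n,x}$. For every $\xi\in[\lambda,\lambda^+)$, we have $h_\xi(\alpha)\leq f_K(\alpha)$ for all but nonstationarily many $\alpha\in S$.
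\end{thm}

\pf Suppose not. Let $\mu^*>\xi$ be a singular strong limit cardinal of cofinality $\cc^+$, and let $\Omega_0=(\mu^*)^{++}$. By \ref{hulls} there is a closed hull $\pi\colon H\to H_\theta$ at some $\alpha$, to which (K4) applies, with $x,\xi,\mu^*\in\ran(\pi)$ and $\pi^{-1}(\xi)>f_K(\alpha)$. Put $\mu=\pi^{-1}(\mu^*)$. By elementarity and (K2),
$$\mu>f_K(\alpha),\qquad H\models\mu^\cc=\mu,\qquad \mu^{+\bar K}=\mu^{+H}.$$
We shall show that $P=P_\alpha$ has an iterate of height at least $\mu^{+H}$, and that this contradicts \ref{bound}.

Let $\U$ be as in (K4), with extenders $E_\beta$. Put $\ell_\beta=lh(E_\beta)$, and put $\ell_\beta=o(\bar K)$ if $\beta$ is the last node. Then $\M^\U_\beta$ agrees with $\bar K$ below $\ell_\beta$, the $\ell_\beta$ increase, and each $lh(E_\beta)$ is a cardinal of $\bar K$.

Let $\rho$ be the largest cardinal of $P$. It is a cardinal of $K$, and $\rho\leq\alpha$. We have
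$$\alpha\leq\ell_0<o(P).$$
The first inequality holds as $\alpha=\crit(\pi)$. The second holds as some proper initial segment of $P$ collapses a cardinal of $\bar K$. This cardinal is $\alpha^{+\bar K}$ if $\lambda$ is a limit cardinal of $K$, by (K4)(a), and it is $\alpha$ otherwise.

Call a node $\beta>0$ {\em full} iff $[0,\beta]_U$ does not drop. For full $\beta$ put $\eta_\beta=\crit(i^\U_{0\beta})$ and $\tau_\beta=i^\U_{0\beta}(\eta_\beta^{+K})$.

\bigskip
{\bf Claim 1.} If $\beta$ is full, then $\ell_\beta\leq\tau_\beta$.

\bigskip
\pf Let $\beta$ be the least counterexample, and write $\eta=\eta_\beta$ and $\tau=\tau_\beta$. Let $E$ be an extender used along $[0,\beta]_U$, say applied to $\M^\U_\gamma$. If $\gamma=0$, then $\crit(E)=\eta$. Otherwise $\gamma$ is full and $\crit(E)<\ell_\gamma\leq\tau_\gamma$. As $\crit(E)$ is a cardinal of $\M^\U_\gamma$, we get $\crit(E)\leq i^\U_{0\gamma}(\eta)$ in either case. Since $E$ is not superstrong,
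$$lh(E)<i_E(\crit(E))\leq i^\U_{0\beta}(\eta).$$
Therefore $\ell_\gamma<\tau$ for all $\gamma<\beta$, whereas $\tau<\ell_\beta$. So $\beta$ is least such that $\M^\U_\beta$ agrees with $\bar K$ below $\tau$. Moreover, $\tau>\ell_0\geq\alpha$. Finally, $\tau$ is a cardinal of $\M^\U_\beta$, hence of $\bar K||\ell_\beta$, and hence of $\bar K$. Now (K4)(c) gives $i^\U_{0\beta}(\eta)\geq\tau$. This is absurd, because $\tau$ is the successor of $i^\U_{0\beta}(\eta)$ in $\M^\U_\beta$.
\done{Claim 1}

{\bf Claim 2.} There is a guided normal tree $\T$ on $P$, with the same order and the same extenders as $\U$, such that $o(\M^\T_\beta)\geq\ell_\beta$ for all $\beta$.

\bigskip
\pf We build $\T$ by recursion, maintaining the following. If $[0,\beta]_U$ drops, then $\M^\T_\beta=\M^\U_\beta$. If $\beta$ is full, then $[0,\beta]_T$ does not drop, $i^\T_{0\beta}(\eta_\beta^{+K})=\tau_\beta$, and $\M^\T_\beta$ and $\M^\U_\beta$ agree below $\tau_\beta$, which is a regular cardinal in both. In the full case $\M^\T_\beta$ embeds naturally into $i^\U_{0\beta}(P)$, so it is well-founded.

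These conditions guarantee that $E_\beta$ is on the sequence of $\M^\T_\beta$. For $\beta=0$ this is because $\ell_0<o(P)$. For full $\beta$ it follows from Claim 1; we cannot have $lh(E_\beta)=\tau_\beta$, as $\tau_\beta$ is a cardinal of $\M^\U_\beta$.

Suppose that $E$ is applied at the node $\gamma$. There is nothing to check if $[0,\gamma]_U$ drops.

Let $\gamma=0$. If $\crit(E)\geq\rho$, then both trees drop, and to the same level, because $\ell_0$ is collapsed to $\rho$ inside $P$. If $\eta=\crit(E)<\rho$, then $\eta^{+K}\leq\rho\leq\ell_0$, so $E$ is total on $K$ and on $P$. These models agree below $\eta^{+K}$, which is regular in both. So their ultrapowers agree below the image of $\eta^{+K}$.

Let $\gamma$ be full. Then $\crit(E)<\tau_\gamma$. Either both trees drop to the same level below $\tau_\gamma$, or $E$ is total on both models. In the latter case the ultrapowers agree below the image of $\tau_\gamma$, by the regularity of $\tau_\gamma$.

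The conditions pass to direct limits. If $\beta$ is a full limit node, then $\delta(\U\upharpoonright\beta)\leq i^\U_{0\beta}(\eta_\beta)$, as in the proof of Claim 1. This ordinal is not Woodin in $\M^\U_\beta$, so $Q(\U\upharpoonright\beta)$ lies below $\tau_\beta$. Hence it is an initial segment of $\M^\T_\beta$, and $\T$ is guided.
\done{Claim 2}

Let $\zeta$ be least with $\ell_\zeta\geq\mu^{+\bar K}$, and put $a=o(\M^\T_\zeta)$. By Claim 2,
$$a\geq\mu^{+H}.$$
For $\beta<\zeta$, $\ell_\beta$ is a cardinal of $\bar K$ below $\mu^{+\bar K}$, so $\ell_\beta\leq\mu$. Hence $\zeta\leq\mu+1$, and for every limit $\beta\leq\zeta$ we have $\M(\T\upharpoonright\beta)=\bar K||\delta$ for some $\delta\leq\mu$. From now on we write $\T$ for $\T\upharpoonright(\zeta+1)$.

In $H$, pick a transitive $N\prec (H_{\mu^+})^H$ of size $\mu$ which contains $\bar K||\mu$, $HC$, $\Git$, and $\Gamma_n$. Then $N$ is closed under $M_n^\#$. Let $r$ be a $\Gamma_n$-certificate for $P$ of height less than $f_K(\alpha)$. Pick a transitive $R\prec H_\lambda$ of size $\kappa$ which contains $N$, $P$, $r$, and $\T$. We apply \S1 to
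$$\A=(R;\in,N,\vec p,\vec a),\qquad \vec p=(\Git,\Gamma_n),\qquad \vec a=(P,r,\T,a).$$
The following statements are true in $\A$.

\bigskip
(i) $\T$ is a normal tree on $P$, its length belongs to $N$, and its last model has height $a$.

(ii) For every limit $\beta<lh(\T)$, $\M(\T\upharpoonright\beta)\in N$, and $Q(\T\upharpoonright\beta)$, as computed from the $M_n^\#$ operator of $N$, is an initial segment of $\M^\T_\beta$.

\bigskip
{\bf Claim 3.} In every copy $\B$ of $\A$, all models of $\T^\B$ are well-founded.

\bigskip
\pf As $f_K(\alpha)<\mu\in N$, \ref{passes} tells us that $\bar P$ is a premouse which passes $\Gamma_n$. By (i), the nodes of $\T^\B$ are well-ordered. Suppose that $\beta$ is the least node whose model is ill-founded.

The earlier models lie in the well-founded part of $\B$. Since $\B$ is an $\omega$-model, it computes their ultrapowers and direct limits correctly up to isomorphism. So $\T^\B\upharpoonright(\beta+1)$ gives a true putative tree on $\bar P$. Also, $\bar N$ is a transitive model of $ZFC^-$ which contains $\Git$, so its $M_n^\#$ operator is correct. By (ii), this putative tree is guided. But its last model is ill-founded, although $\bar P$ passes $\Gamma_n$. This is a contradiction.
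\done{Claim 3}

By Claim 3 and \ref{bound}, $a<\mu^{+H}$. We saw above that $a\geq\mu^{+H}$.
\done{\ref{short}}

\section{The existence of $M_n^\#$.}

We keep $\kappa$, $\lambda$, and $S$ as in \S2, but we no longer assume $(*)_{n,x}$. Instead we assume the following bounding principle throughout this section.

\bigskip
$(B)$ \quad For every $f\colon\lambda\to\lambda$ there is $\xi\in[\lambda,\lambda^+)$ such that $\{\alpha\in S : f(\alpha)<h_\xi(\alpha)\}$ is stationary.

\bigskip
By \ref{hulls}, for every $f\colon\lambda\to\lambda$ and every $p\in H_\theta$ there is then a closed hull $\pi\colon H\to H_\theta$ at some $\alpha$, with $p\in\ran(\pi)$ and $f(\alpha)<\alpha^{+H}$. We say that such a hull is {\em taller than $f$}.

\begin{lemma}\label{reflect}
If $M_n^\#(y)$ exists for all $y\subset\kappa$, then $M_n^\#(A)$ exists for all $A\subset\lambda$.
\end{lemma}

\pf We may assume that $A$ is unbounded. Let $f(\alpha)<\lambda$ exceed the rank of $M_n^\#(A\cap\alpha)$ and the height of some $\Git$-certificate for it. Let $\pi\colon H\to H_\theta$ be a closed hull at $\alpha$ which is taller than $f$, with $A\in\ran(\pi)$. Put $y=A\cap\alpha=\pi^{-1}(A)$ and $P=M_n^\#(y)$. Let $r$ be such a certificate for $P$, and let $t$ be the theory which codes $P$.

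As $\lambda^\cc=\lambda$, we have $H\models\alpha^\cc=\alpha$. In $H$, pick a transitive $N\prec(H_{\alpha^+})^H$ of size $\alpha$ which contains $y$, $f(\alpha)$, $HC$, and $\Git$. Pick a transitive $R\prec H_\lambda$ of size $\kappa$ which contains $N$, $P$, $r$, and $t$. We apply \S1 with $\mu=\alpha$, $\vec p=(\Git,y)$, and $\vec a=(P,r,t)$.

In any copy $\B$, $\bar P$ is countably iterable by \ref{passes}, and it has the first order properties of $M_n^\#(\bar y)$. So $\bar P=M_n^\#(\bar y)$, and $\bar t$ is its theory. Now $\bar y$ depends only on $Y^\B$. Hence two copies with the same $Y^\B$ agree on $t$, and \ref{absorb} gives $t\in H$.

Therefore $P\in H$, and $H\models P=M_n^\#(y)$. By elementarity, $\pi(P)=M_n^\#(A)$.
\done{\ref{reflect}}

\begin{lemma}\label{models}
Suppose that $M_n^\#(A)$ exists for all $A\subset\lambda$. Then every $A\subset\lambda$ belongs to a transitive model of $ZFC$ which is closed under $M_n^\#$.
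\end{lemma}

\pf Let $F$ be the set of pairs $(z,u)$ such that $z$ is a bounded subset of $\lambda^+$ and $u$ belongs to the theory which codes $M_n^\#(z)$. Elementary substructures of $M_n^\#(z)$ collapse to mice of the same form. So the hierarchy $L_\nu[y,F]$, $\nu<\lambda^+$, satisfies condensation for elementary substructures. Also, if $\pi\colon H\to H_\theta$ is a closed hull at $\alpha$, then $H$ computes $L_\nu[y,F]$ correctly whenever $y\in H$, $y\subset\alpha$, and $\nu<\alpha^{+H}$.

First let $y$ be bounded in $\lambda$. We claim that $L_\lambda[y,F]$ has no largest cardinal. Suppose that $\rho$ is the largest one. Let $f(\alpha)<\lambda$ be such that $L_{f(\alpha)}[y,F]$ contains an injection of $\alpha$ into $\rho$. Take a closed hull at some $\alpha$ which is taller than $f$ and has $y$ and $\rho$ in its range. Then $\rho<\alpha$, and the injection belongs to $H$. But $\alpha$ is a cardinal of $H$.

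By this claim, condensation, and the regularity of $\lambda$, the structure $L_\lambda[y,F]$ satisfies $ZFC$ in the language with $F$. So does $L_\nu[y,F]$ for cofinally many $\nu<\lambda$.

Now let $A\subset\lambda$, and let $f(\alpha)>\alpha$ be such a $\nu$ for $y=A\cap\alpha$. Take a closed hull at some $\alpha$ which is taller than $f$ and has $A$ in its range. Then $L_{f(\alpha)}[A\cap\alpha,F]\in H$, and its image under $\pi$ is as desired.
\done{\ref{models}}

\begin{thm}\label{induction}
Assume $\kappa^\cc=\kappa$, $2^\kappa=\lambda$, and $(B)$. Then $M_n^\#(A)$ exists for all $n<\omega$ and all $A\subset\lambda$.
\end{thm}

\pf We use induction on $n$. By \ref{reflect}, it is enough at each step to treat subsets of $\kappa$.

Let $x\subset\kappa$. The second paragraph of the proof of \ref{models}, with $F=\emptyset$, shows that $\lambda$ is a limit cardinal of $L[x]$. So $f(\alpha)=\alpha^{+L[x]}$ defines a function from $\lambda$ to $\lambda$. Let $\pi\colon H\to H_\theta$ be a closed hull at $\alpha$ which is taller than $f$, with $x\in\ran(\pi)$. Then $\mathcal P(\alpha)\cap L[x]\subset H$, and $\{X\in\mathcal P(\alpha)\cap L[x] : \alpha\in\pi(X)\}$ is a normal $L[x]$-ultrafilter. It is countably complete, as ${}^\omega H\subset H$. So its ultrapower is well-founded, and $x^\#$ exists by Kunen's theorem. This is the case $n=0$.

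Now suppose that the theorem holds for $n$, and that $M_{n+1}^\#(x)$ does not exist for some $x\subset\kappa$. Using $2^\kappa=\lambda$, let $A_0\subset\lambda$ code $H_\lambda$. Call $Z$ {\em suitable} iff it is a transitive model of $ZFC$ which contains $A_0$ and is closed under $M_n^\#$. By \ref{models}, every subset of $\lambda$ belongs to a suitable model.

Let $Z$ be suitable. Then $(H_\lambda)^Z=H_\lambda$. So $Z$ computes $\cc$, $\kappa^+$, and $S$ correctly, and $Z\models\kappa^\cc=\kappa$. As $2^{\aleph_1}\leq\kappa$, every $(\omega_1+1)$-strategy for a countable premouse belongs to $H_\lambda$. So $Z$ computes $\Git$ and $\Gamma_n$ correctly, and $Z\models(*)_{n,x}$. By (K3), all suitable models compute the same $K||\lambda$. Hence they all compute the same function $f_K$.

By $(B)$ there is $\xi$ such that $\{\alpha\in S : f_K(\alpha)<h_\xi(\alpha)\}$ is stationary. Let $Z$ be suitable with $b_\xi\in Z$. Applying \ref{short} inside $Z$, we get a club $C\subset\lambda$ such that $h_\xi(\alpha)\leq f_K(\alpha)$ for all $\alpha\in C\cap S$. This is a contradiction.
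\done{\ref{induction}}

\section{Transversals and canonical functions.}

It remains to connect $(B)$ with the principles from the introduction. The next lemma combines standard devices.

\begin{lemma}\label{transversal}
Assume $\kappa^\cc=\kappa$. If $(B)$ fails, then $TH(\kappa^+)$ holds.
\end{lemma}

\pf Let $f$ witness the failure of $(B)$. The indices $\xi$ below range over $[\lambda,\lambda^+)$. By diagonalization, pick pairwise eventually different functions $u_\xi\colon\lambda\to\lambda$. For each limit $\alpha\in\lambda\setminus S$ pick a cofinal $d_\alpha\subset\alpha$ of size at most $\cc$. For limit $\alpha<\lambda$ put
$$(W_\alpha,\ g_\xi(\alpha))=\begin{cases}(f(\alpha)+1,\ h_\xi(\alpha))&\text{if }\alpha\in S,\\ ({}^{d_\alpha}\alpha,\ u_\xi\upharpoonright d_\alpha)&\text{otherwise.}\end{cases}$$
Then $|W_\alpha|\leq\kappa$. For each $\xi$ we have $g_\xi(\alpha)\in W_\alpha$ on a club. For $\xi'<\xi$ we have $g_{\xi'}(\alpha)\neq g_\xi(\alpha)$ on a club.

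Using diagonal intersections, pick clubs $C_\xi$ of limit ordinals such that $g_\xi(\alpha)\in W_\alpha$ for all $\alpha\in C_\xi$, and such that for each $\xi'<\xi$ we have $g_{\xi'}(\alpha)\neq g_\xi(\alpha)$ for all large $\alpha\in C_\xi$. For $\beta\geq\min(C_\xi)$ put
$$t_\xi(\beta)=(\alpha,g_\xi(\alpha)),\quad\text{where }\alpha=\max(C_\xi\cap(\beta+1)).$$
For fixed $\beta$ there are at most $\kappa$ possible values, so we may regard each $t_\xi$ as a function into $\kappa$. If $\xi'<\xi$ and $t_{\xi'}(\beta)=t_\xi(\beta)$, then $g_{\xi'}$ and $g_\xi$ agree at $\max(C_\xi\cap(\beta+1))$. This happens for only boundedly many $\beta$.
\done{\ref{transversal}}

Theorem \ref{main} follows from \ref{transversal} and \ref{induction}. Its last sentence uses the theorem of Martin, Steel, and Woodin that $PD$ holds if $M_n^\#(x)$ exists and is $\omega_1$-iterable for all $n$ and all reals $x$ (cf.\ \cite{Nee}).

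Let us also derive \ref{maincor}. Its hypotheses give $\kappa^\cc=\kappa$ and $2^\kappa=\kappa^+$. Statement (a) refutes $TH(\kappa^+)$ by \cite{BK}. So does (b). For suppose that $(t_\xi:\xi<\kappa^{++})$ witnessed $TH(\kappa^+)$. Take $X\prec H_\theta$ which contains this sequence, such that $|X\cap\kappa^{++}|=\kappa^+$ and $|X\cap\kappa^+|=\kappa$. Then the values of the functions $t_\xi$, $\xi\in X$, at $\sup(X\cap\kappa^+)$ would be $\kappa^+$ distinct ordinals below $\kappa$. Finally, (c) implies $(B)$ directly, so that \ref{induction} applies.

The hypothesis $2^\kappa=\kappa^+$ was used only to make $f_K$ independent of the suitable model. The hypothesis $\kappa^\cc=\kappa$ is essential to our proof, because a piece must contain all the reals and must belong to the hull. At $\kappa=\aleph_1$ the hulls are at best countably closed. We do not know whether \ref{maincor} remains true there.

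\end{document}
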